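# Degrees and leading terms of generalized Whittaker multiplicities for all finite reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Wang determined the degree in $q$ and the leading coefficient of the generalized Whittaker multiplicities of finite symplectic and orthogonal groups, for $p>3(h-1)$ and large $q$. We prove the degree formula for every connected reductive group in very good characteristic and give a uniform geometric formula for the leading coefficient. The main step is a vanishing theorem valid for every $q$: if the expected leading coefficient is zero, then the multiplicity is zero. It rests on a purity theorem for generalized Whittaker averages of conjugation-equivariant perverse sheaves.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb F_q$, with Frobenius map $F$, Lie algebra $\mathfrak g$ and nilpotent cone $\mathcal N$. We assume throughout that the characteristic $p$ is *very good*. This means $p\nmid n+1$ for factors of type $A_n$, $p>2$ for types $B,C,D$, $p>3$ for $G_2,F_4,E_6,E_7$, and $p>5$ for $E_8$.

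For $e\in\mathcal N^F$, let $O_e$ be its geometric orbit and $\Gamma_e$ its generalized Gelfand–Graev character. For $\pi\in\operatorname{Irr}(G^F)$, let $O_\pi$ be its wave front orbit. Put

$$m_e(\pi)=\langle\pi,\Gamma_e\rangle,\qquad d(e)=\tfrac12\dim O_e,\qquad d(\pi)=\tfrac12\dim O_\pi .$$

### Previous results

- Kawanaka [Kaw] expressed the characters $\Gamma_e$ of $\mathrm{GL}_n$ and $\mathrm U_n$ through Green polynomials.
- For general $G$, Lusztig [L2] and Taylor [T2] expressed $\Gamma_e$ through intersection cohomology and proved that $O_\pi$ exists. Moreover, $m_e(\pi)\ne0$ implies $e\in\overline{O}_\pi$ [AA, T2]. Digne, Lehrer and Michel [DLM] computed inner products of the $\Gamma_e$ with characteristic functions of character sheaves.
- Let $h$ be the Coxeter number. For symplectic and orthogonal groups with $p>3(h-1)$ and $q$ large, Wang [W] proved that $\{e:m_e(\pi)\neq0\}$ is the closure of its intersection with $O_\pi$, for a combinatorial order on rational orbits. See [LW2] for special orthogonal groups and [De] for a related $p$-adic theorem.
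- Under Wang's hypotheses, Li and Wang [LW1] proved that $m_e(\pi)$ is a polynomial in $q$. When it is nonzero, they showed that its degree is $d(\pi)-d(e)$ and computed its leading coefficient.

The proofs in [W, LW1] use Fourier–Jacobi descent and the theta correspondence, which are specific to classical groups.

### New results

For $x\in\mathcal N^F$ put $A(x)=C_G(x)/C_G(x)^\circ$. Let

$$\nu_x:\widetilde O_x\to\overline O_x$$

be the normalization of $\overline O_x$ in the function field of $G/C_G(x)^\circ$. It is a finite morphism defined over $\mathbb F_q$. Define

$$\beta(e,x)=\frac{|\nu_x^{-1}(e)^F|}{|A(x)^F|},\qquad L_e(\pi)=\sum_{x\in O_\pi^F/G^F}\beta(e,x)\,m_x(\pi)\ \ge 0 .$$

Write $e\preceq x$ if $\beta(e,x)>0$. In (3.2) we attach a polynomial $P_{e,\pi}\in\mathbb Q[T]$ to each pair $(e,\pi)$.

**Theorem A.** *Fix a root datum. As $q$, $G$, $e$ and $\pi$ vary, with $G$ having this root datum and $p$ very good, only finitely many polynomials $P_{e,\pi}$ occur. For every $q$ they have the following properties.*

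(a) *$m_e(\pi)=P_{e,\pi}(q)$. Moreover, given $\pi$, there are an integer $N\geq 1$ and characters $\pi_n\in\operatorname{Irr}(G^{F^n})$, for $n\equiv1\pmod N$, such that $m_e(\pi_n)=P_{e,\pi}(q^n)$ for all $e\in\mathcal N^F$.*

(b) *If $L_e(\pi)>0$, then $P_{e,\pi}$ has degree $d(\pi)-d(e)$ and leading coefficient $L_e(\pi)$.*

(c) *If $L_e(\pi)=0$, then $P_{e,\pi}=0$.*

**Corollary B.** *There are constants $q_0$ and $C$, depending only on the root datum, with the following properties.*

(i) *For every $q$, if $m_e(\pi)\ne0$, then $e\preceq x$ for some $x\in O_\pi^F$ with $m_x(\pi)\ne0$. For $q\ge q_0$ the converse holds.*

(ii) *For every $q$, either $m_e(\pi)=0$ or $C^{-1}\le q^{d(e)}m_e(\pi)/\pi(1)\le C$.*

Thus the degree, the leading coefficient and the rational support are described uniformly for all irreducible characters in all types, including exceptional and spin groups. For symplectic and orthogonal groups, the condition $p>3(h-1)$ is replaced by $p\neq2$. Full orthogonal groups are treated in §7, which also shows that the converse in (i) can fail for small $q$.

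For classical groups, [W, LW1] also compute the numbers $m_x(\pi)$, $x\in O_\pi^F$, from Lusztig parameters, and show that the polynomials depend only on the combinatorial type of those parameters. We neither use nor extend these two statements.

The main point is (c). The number $L_e(\pi)$ can vanish even when $e\in\overline O_\pi$, and one must then show that all lower coefficients vanish too. For this we prove the following theorem. Let $U$ and $\eta:U\to\mathbb G_a$ be the unipotent group and the homomorphism that define $\Gamma_e$, and let $\mathrm{AS}$ denote the Artin–Schreier sheaf (see §2).

**Theorem C.** *Let $A$ be a conjugation-equivariant perverse sheaf on $G$, defined over $\mathbb F_q$. Let $\mathrm{mult},\mathrm{pr}:G\times U\to G$ be multiplication and projection, and put*

$$\mathcal K=\mathrm{mult}^*A\otimes\mathrm{AS}(\eta)[\dim U].$$

*Then $\mathrm{pr}_!\mathcal K\cong\mathrm{pr}_*\mathcal K$, and this complex is perverse. If $A$ is pure of weight $w$, then it is pure of weight $w+\dim U$.*

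**Credit for ideas.** Section 3 is a rearrangement of Lusztig's Fourier transform method [L2]. Deducing exactness from the agreement of two averaging functors follows Bezrukavnikov, Braverman and Mirković [BBM]. Related results on Whittaker functors appear in [Gi, Lo, DF] in characteristic zero, and in [BD] for regular $e$. Our use of orthogonality of trace functions follows Katz [Kat]. An analogous degree formula for modular representations of Lie algebras is due to Bezrukavnikov and Losev [BL].

## 2. Notation and quoted results

"Bounded" means bounded in terms of the root datum only. We fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. All functors are derived.

Fix a nontrivial additive character $\psi$ of $\mathbb F_q$; over $\mathbb F_{q^n}$ we use $\psi\circ\mathrm{Tr}$. For a regular function $f$, let $\mathrm{AS}(f)$ be the rank one local system with trace function $\bar\psi\circ f$. Fix a nondegenerate invariant symmetric form $(\ ,\ )$ on $\mathfrak g$, defined over $\mathbb F_q$. For a function $f$ on $\mathfrak g^F$ put

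$$\hat f(y)=\sum_{\xi\in\mathfrak g^F}f(\xi)\,\psi((\xi,y)).$$

Let $\mathcal U$ be the unipotent variety. Fix a Springer isomorphism $\log:\mathcal U\to\mathcal N$ over $\mathbb F_q$ coming from a Bardsley–Richardson map, normalized to have differential the identity at $1$ [BR, 9.3], [T2, §4].

The following description of $\Gamma_e$ is standard [T2, §§3–5]. For $e\in\mathcal N^F$, let $\lambda=\lambda_e$ be the inverse of an associated cocharacter defined over $\mathbb F_q$. Let $\mathfrak g=\bigoplus\mathfrak g_i$ be its grading. Let $P^-$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\le0}$, and let $U$ be the product of the root subgroups of weight at least $2$. Then

$$e\in\mathfrak g_{-2},\quad C_G(e)\subset P^-,\quad \mathfrak c_{\mathfrak g}(e)=\operatorname{Lie}C_G(e),\quad d(e)=\dim U+\tfrac12\dim\mathfrak g_1. \tag{2.1}$$

The map $\log$ identifies $U$ with $\mathfrak g_{\ge2}$. The function $\eta(u)=(e,\log u)$ is a homomorphism with differential $(e,\cdot)$, and $\eta(\lambda(t)u\lambda(t)^{-1})=t^2\eta(u)$. The character $\Gamma_e$ equals $q^{-\dim\mathfrak g_1/2}\operatorname{Ind}_{U^F}^{G^F}(\psi\circ\eta)$. So for any invariant function $f$ on $G^F$ or on $\mathcal U^F$,

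$$m_e(f)=q^{-d(e)}\sum_{u\in U^F}f(u)\,\bar\psi(\eta(u)). \tag{2.2}$$

In particular $m_0(f)=f(1)$. Some authors label $\Gamma_e$ by the opposite member of an $\mathfrak{sl}_2$-triple. This only permutes the rational orbits within each geometric orbit.

Consider the $F$-stable pairs $\iota=(O_\iota,\mathcal E_\iota)$, where $\mathcal E_\iota$ is an irreducible equivariant local system on a nilpotent orbit $O_\iota$. Give each $\mathcal E_\iota$ a Frobenius structure of finite order. Let $X_\iota$ be the trace function of $IC(\overline O_\iota,\mathcal E_\iota)$, placed in degree $0$ on $O_\iota$. Put

$$c_\iota=\tfrac12\bigl(\dim G-\dim O_\iota-\dim Z(L_\iota)\bigr),$$

where $L_\iota$ is the Levi subgroup attached to $\iota$ by the generalized Springer correspondence.

Besides the basic theory of perverse sheaves and weights [BBD], we use the following published results. None requires $q$ to be large.

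**(Q1)** [L2, 11.2], [T2, §14]. There is $x\in O_\pi^F$ with $m_x(\pi)\ne0$. If $m_e(\pi)\neq0$, then $e\in O_\pi$ or $d(e)<d(\pi)$.

**(Q2)** [L1, §24]. The stalks of $IC(\overline O_\iota,\mathcal E_\iota)$ vanish in odd degrees. In degree $2i$ the Frobenius eigenvalues are $q^i$ times roots of unity. The stalk dimensions are given by Lusztig's algorithm, and hence are bounded. For a fixed orbit $O$, the restrictions to $O^F$ of the $X_\iota$ with $O_\iota=O$ are linearly independent.

**(Q3)** [L1, 11.2, 23.1, 25.1–25.2]. The character sheaves are partitioned into sets $\widehat G_{\mathcal L}$ of bounded size. These are indexed by the Weyl group orbits of Kummer local systems $\mathcal L$ on a maximal torus. The $F$-stable character sheaves $A$ have Frobenius structures, pure of weight $\dim G$, whose trace functions $\chi_A$ form an orthonormal basis of the class functions on $G^F$. This normalization is preserved when $F$ is replaced by $F^n$.

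**(Q4)** [DLM, Theorem 4.1], [T1]. We have

$$\chi_A|_{\mathcal U^F}=\sum_\iota n_{A,\iota}\,q^{c_\iota}X_\iota\circ\log,$$

where the $n_{A,\iota}$ are bounded. Up to roots of unity, they are inner products of characters on cosets of relative Weyl groups.

**(Q5)** [L2, §§5–7], extended to very good $p$ in [Le] and [T2, §§6–11]. There is an involution $\iota\mapsto\hat\iota$, given by tensoring with the sign character, such that

$$q^{-\dim O_\iota/2}\,\widehat{X_\iota}\big|_{\mathcal N^F}=\gamma_\iota\, q^{c_{\hat\iota}}X_{\hat\iota},\qquad|\gamma_\iota|=1 .$$

**(Q6)** (Gabber) [Fu, Theorem 3]. If a pure perverse sheaf has rational Frobenius traces over all finite extensions of $\mathbb F_q$, then so does its intermediate extension.

**(Q7)** (Contraction) [Sp], [Br]. Let $\mathbb G_m$ act on $X\times\mathbb A^m$, trivially on $X$ and linearly with positive weights on $\mathbb A^m$. Let $\varpi$ be the projection to $X$ and $i$ the zero section. For an equivariant complex $M$, the natural maps $\varpi_*M\to i^*M$ and $i^!M\to\varpi_!M$ are isomorphisms.

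**(Q8)** (Orthogonality) [Kat, §1.7]. Let $S,S'$ be geometrically simple perverse sheaves, pure of weight $0$, on an affine variety $X$ over $\mathbb F_q$. Let $t_{S,n}$ denote the trace function over $\mathbb F_{q^n}$. As $n\to\infty$, the sum $\sum_{X(\mathbb F_{q^n})}t_{S,n}\overline{t_{S',n}}$ tends to $1$ if $S=S'$. It tends to $0$ if $S$ and $S'$ are not geometrically isomorphic.

## 3. The polynomials

Let $\mathcal R$ be a set of representatives of the $G^F$-orbits in $\mathcal N^F$. Its size is bounded, as are the orders $|A(x)|$. For $x\in\mathcal R$ put

$$I_x=IC\bigl(\overline O_x,\ (\nu_{x*}\overline{\mathbb Q}_\ell)|_{O_x}\bigr),$$

placed in degree $0$ on $O_x$ and extended by zero to $\mathfrak g$. Let $t_x$ be its trace function divided by $|A(x)^F|$. By (Q2),

$$t_x(e)=\sum_{i\ge0}a_i(e,x)\,q^i,\qquad a_i(e,x)=\frac{\operatorname{tr}(F,\mathcal H_e^{2i}I_x)}{q^i\,|A(x)^F|}.$$

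Define

$$K_{e,x}(T)=\sum_{i\ge0}a_i(e,x)\,T^{d(x)-d(e)-i}.$$

**Lemma 3.1.**

1. *The numbers $|A(x)^F|\,a_i(e,x)$ are bounded integers, and $a_0(e,x)=\beta(e,x)$.*
2. *On $O_x^F$, the function $t_x$ is the indicator function of the $G^F$-orbit of $x$.*
3. *The matrix $K(T)=(K_{e,x}(T))_{e,x\in\mathcal R}$ has entries in $\mathbb Q[T]$ and diagonal entries $1$. An off-diagonal entry vanishes unless $d(e)<d(x)$.*

*Proof.* By (Q2), $|A(x)^F|a_i(e,x)$ is a sum of boundedly many roots of unity. Let $n\equiv1$ modulo their orders. The trace of $F^n$ on the stalk of $I_x$ at $e$ is then $|A(x)^F|\sum_i a_i(e,x)q^{ni}$, and it is rational by (Q6). As there are infinitely many such $n$, each $a_i(e,x)$ is rational. A rational sum of roots of unity is an integer.

Since $\widetilde O_x$ is normal, $\mathcal H^0I_x=\nu_{x*}\overline{\mathbb Q}_\ell$. Hence $a_0=\beta$.

Over $O_x$, the map $\nu_x$ is the covering $G/C_G(x)^\circ\to O_x$. By Lang's theorem, $G^F$ acts transitively on the rational points of its source. The fibre over $x$ has $|A(x)^F|$ rational points. This proves 2. Part 3 follows from 2 and the support condition for intersection cohomology. ∎

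Define an invariant function on $\mathcal U^F$ by $\Phi_x=q^{-d(x)}\,\widehat{t_x}\circ\log$.

**Lemma 3.2.** *We have $m_e(\Phi_x)=K_{e,x}(q)$ and $\beta(0,x)=|A(x)^F|^{-1}$.*

*Proof.* Put $\Sigma=e+\mathfrak g_{\ge-1}=e+\mathfrak g_{\ge2}^\perp$. By (2.2) and orthogonality of additive characters,

$$m_e(\Phi_x)=q^{\dim U-d(e)-d(x)}\sum_{\xi\in\Sigma^F}t_x(\xi). \tag{3.1}$$

The action map $G\times\Sigma\to\mathfrak g$ is smooth. Indeed, the orthogonal complement of $[\mathfrak g,\xi]+\mathfrak g_{\ge-1}$, for $\xi\in\Sigma$, is $\mathfrak c_{\mathfrak g}(\xi)\cap\mathfrak g_{\ge2}$. The lowest graded component of a nonzero element of this space would commute with $e$, contrary to (2.1).

Put $J=I_x|_\Sigma$ and $D=2d(x)-\dim U$. The pullback of $I_x$ to $G\times\Sigma$ is $\overline{\mathbb Q}_\ell\boxtimes J$. The local system defining $I_x$ is self-dual, and $\Sigma$ has codimension $\dim U$. Hence the Verdier dual of $J$ is $J[2D](D)$.

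The action $(g,c)\cdot\xi=c^2\operatorname{Ad}(g)\xi$ of $G\times\mathbb G_m$ lifts to $G/C_G(x)^\circ$, by $h\mapsto gh\lambda_x(c)^{-1}$. So $I_x$ is equivariant for it. Therefore $J$ is equivariant for $\xi\mapsto c^2\operatorname{Ad}(\lambda_e(c))\xi$, which contracts $\Sigma$ to $e$. By (Q7), $R\Gamma(\Sigma,J)=J_e$.

Thus $R\Gamma_c(\Sigma,J)$ is dual to $J_e[2D](D)$. The trace formula and (Q2) give

$$\sum_{\xi\in\Sigma^F}t_x(\xi)=q^D\sum_i\overline{a_i(e,x)}\,q^{-i}.$$

Since the $a_i$ are rational, (3.1) gives the first assertion.

For $e=0$, the same contraction gives $\mathcal H^0_0I_x=H^0(\widetilde O_x,\overline{\mathbb Q}_\ell)$. This space is one-dimensional, so $\nu_x^{-1}(0)$ is a single point. ∎

Since $K(q)$ is invertible, the $\Phi_x$ form a basis of the invariant functions on $\mathcal U^F$. For a class function $f$, write $f|_{\mathcal U^F}=\sum_{x\in\mathcal R}\mu_f(x)\Phi_x$. Equivalently, $\mu_f$ is $K(q)^{-1}$ applied to the vector $(m_e(f))_{e\in\mathcal R}$. Define

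$$P_{e,\pi}(T)=\sum_{x\in\mathcal R}K_{e,x}(T)\,\mu_\pi(x). \tag{3.2}$$

By Lemma 3.2, $P_{e,\pi}(q)=m_e(\pi)$.

The next lemma is well known. We include a proof that makes no assumption on $q$ or on the centre of $G$.

**Lemma 3.3.** *The span $V_{\mathcal L}$ of the functions $\chi_A$, for $F$-stable $A\in\widehat G_{\mathcal L}$, is spanned by irreducible characters.*

*Proof.* Let $T_0\subset B$ be a maximal torus and a Borel subgroup. By [L1, §12], each $A\in\widehat G_{\mathcal L}$ is, up to shift, a direct summand of a complex $\bar K_w^{\mathcal L}$, where $w$ fixes $\mathcal L$. This complex is the direct image under $G\times G/B\to G$ of a complex whose restriction to $G\times\{hB\}$ is $M(h^{-1}gh)$. Here $M$ is the intersection complex of the local system on $BwB$ defined by $\mathcal L$. It transforms by $\mathcal L$ under both left and right translation by $T_0$.

Suppose that $\mathcal L'$ is not conjugate to $\mathcal L$. Compute the stalk at $z$ of the convolution $\bar K_w^{\mathcal L}*\bar K_{w'}^{\mathcal L'}$ by projecting to $G/B\times G/B$. The fibre over $(hB,h'B)$ contributes

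$$R\Gamma_c\bigl(G,\ M(h^{-1}gh)\otimes M'(h'^{-1}g^{-1}zh')\bigr).$$

We may choose representatives with $h'=h\dot v$, where $\dot v$ normalizes $T_0$. Under $g\mapsto g\,hth^{-1}$, $t\in T_0$, the coefficient complex transforms by the nontrivial local system $\mathcal L\otimes(v\mathcal L')^{-1}$. Its cohomology therefore vanishes.

Hence $V_{\mathcal L}*V_{\mathcal L'}=0$, so no irreducible character occurs both in an element of $V_{\mathcal L}$ and in an element of $V_{\mathcal L'}$. The spaces $V_{\mathcal L}$ together span all class functions by (Q3). The lemma follows. ∎

**Proposition 3.4.** *The numbers $\mu_\pi(x)$ lie in a finite subset of $\mathbb Q$ that depends only on the root datum. Hence only finitely many polynomials $P_{e,\pi}$ occur. Moreover,*

$$P_{e,\pi}(T)=L_e(\pi)\,T^{d(\pi)-d(e)}+\text{terms of lower degree},\qquad L_0(\pi)>0. \tag{3.3}$$

*Proof.* Decomposing $I_x$ into isotypic parts shows that $t_x$ is a linear combination of the $X_\iota$ with $O_\iota=O_x$. Lemma 3.1(2) and the linear independence in (Q2) then give

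$$X_\iota=\sum_{x\in\mathcal R\cap O_\iota}X_\iota(x)\,t_x .$$

Combining this with (Q4) and (Q5), we obtain

$$\chi_A|_{\mathcal U^F}=\sum_\iota\ \sum_{x\in\mathcal R\cap O_\iota}n_{A,\hat\iota}\,\gamma_\iota^{-1}X_\iota(x)\,\Phi_x .$$

Here $|X_\iota(x)|\le|A(x)|$, so $\mu_{\chi_A}$ is bounded. By Lemma 3.3 and (Q3), $\pi$ is a combination of boundedly many $\chi_A$, with coefficients of absolute value at most $1$. Hence $\mu_\pi$ is bounded.

By Lemma 3.1, the entries of $K(q)^{-1}$ are rational with bounded denominators. The $m_e(\pi)$ are integers, so the $\mu_\pi(x)$ are also rational with bounded denominators. This proves the first assertion. The second follows from (3.2) and Lemma 3.1(1).

Finally,

$$m_e(\pi)=\mu_\pi(e)+\sum_{d(x)>d(e)}K_{e,x}(q)\mu_\pi(x).$$

By (Q1) and descending induction, $\mu_\pi(x)=m_x(\pi)$ whenever $d(x)\ge d(\pi)$, and this number is zero unless $x\in O_\pi$. Since $a_0=\beta$, the expansion in (3.3) follows. The inequality $L_0(\pi)>0$ follows from Lemma 3.2 and (Q1). ∎

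## 4. Proof of Theorem C

Write $h^t=\lambda(t)^{-1}h\lambda(t)$. Let $Y=G\times U\times\mathbb A^1$, with coordinates $(g,v,t)$, and let $j:Y^\circ\to Y$ be the open subset $t\ne0$. Let $\mathcal M$ be the pullback of $\mathcal K$ to $Y^\circ$ under $(g,v,t)\mapsto(g,v^t)$. Thus

$$\mathcal M=a^*A\otimes\mathrm{AS}\bigl(t^{-2}\eta(v)\bigr)[\dim U],\qquad a(g,v,t)=gv^t .$$

**Lemma 4.1.** *If $v_0\neq1$, then the stalk of $j_*\mathcal M$ at $(g_0,v_0,0)$ is zero.*

*Proof.* We work over $\overline{\mathbb F}_q$. We construct a one-parameter family of maps that is constant along $t=0$ but twists $\mathcal M$ by a nontrivial Artin–Schreier sheaf.

*Step 1: a factorization.* Since $U\cap P^-=1$, (2.1) shows that $\operatorname{Ad}(v_0)^{-1}e-e$ is a nonzero element of $\mathfrak g_{\ge0}$. The form pairs $\mathfrak g_{\ge0}$ perfectly with $\mathfrak g_{\le0}$, and $e\perp\mathfrak g_{\le1}$. So there is $y\in\mathfrak g_{\le0}$ with

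$$(e,\operatorname{Ad}(v_0)y)=1 .$$

A neighbourhood of $1$ in $P^-$ is isomorphic to an open subset of affine space. We can therefore choose a morphism $\gamma$ from an open neighbourhood of $0\in\mathbb A^1$ to $P^-$, with $\gamma(0)=1$ and $\gamma'(0)=y$.

Let $x_\alpha:\mathbb G_a\to U_\alpha$ run over the root subgroups of $\lambda$-weight $1$, in a fixed order. Multiplication

$$P^-\times\prod_\alpha U_\alpha\times U\to G$$

is an open immersion. So for $(v,\epsilon)$ in an open neighbourhood of $U\times\{0\}$ there is a unique factorization

$$v\,\gamma(\epsilon)=b\,u,\qquad b=b_0\prod_\alpha x_\alpha(b_\alpha),\quad b_0\in P^-,\quad u\in U, \tag{4.1}$$

and $b_0$, $b_\alpha$, $u$ are regular in $(v,\epsilon)$. At $\epsilon=0$ we have $b_0=1$, $b_\alpha=0$ and $u=v$. Hence

$$b_\alpha=\epsilon\, b'_\alpha(v,\epsilon),\qquad \eta(u)=\eta(v)+\epsilon\,\theta(v,\epsilon)$$

for regular functions $b'_\alpha$ and $\theta$.

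Differentiate $v\gamma(\epsilon)v^{-1}=b\cdot uv^{-1}$ at $\epsilon=0$. The derivative of $b$ lies in $\mathfrak g_{\le1}$, which is orthogonal to $e$. Also $\eta(u)-\eta(v)=\eta(uv^{-1})$ and $d\eta=(e,\cdot)$. Therefore $\theta(v,0)=(e,\operatorname{Ad}(v)y)$. In particular,

$$\theta(v_0,0)=1. \tag{4.2}$$

*Step 2: the family of maps.* Let $s$ be the coordinate on a further affine line, and substitute $\epsilon=st^2$ in (4.1). For $t\ne0$ define

$$\Theta(g,v,t,s)=\bigl((\gamma^t)^{-1}g\,b^t,\ u,\ t\bigr)\in Y .$$

The map $(h,t)\mapsto h^t$ extends to a morphism $P^-\times\mathbb A^1\to P^-$. Moreover,

$$x_\alpha(b_\alpha)^t=x_\alpha(t^{-1}b_\alpha)=x_\alpha(st\,b_\alpha').$$

So $\gamma^t$ and $b^t$ extend regularly across $t=0$, where both equal $1$.

Thus $\Theta$ extends to an open neighbourhood $Z$ of the whole divisor $\{t=0\}$ in $Y\times\mathbb A^1$. On that divisor it agrees with the projection $\tau:Z\to Y$. Since $\Theta$ also preserves the coordinate $t$, its differential is surjective along the divisor. After shrinking $Z$ around the divisor, we may assume that $\Theta$ is smooth.

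*Step 3: the twist.* On $t\neq0$, equation (4.1) gives

$$a\circ\Theta=(\gamma^t)^{-1}g\,b^tu^t=(\gamma^t)^{-1}(gv^t)\gamma^t,\qquad t^{-2}\eta(u)=t^{-2}\eta(v)+s\,\theta(v,st^2).$$

Since $A$ is conjugation-equivariant,

$$\Theta^*\mathcal M\cong\tau^*\mathcal M\otimes\mathrm{AS}\bigl(s\,\theta(v,st^2)\bigr).$$

The last factor is a local system on all of $Z$. Smooth base change and the projection formula now give

$$\Theta^*j_*\mathcal M\cong\tau^*j_*\mathcal M\otimes\mathrm{AS}\bigl(s\,\theta(v,st^2)\bigr)\quad\text{on }Z .$$

Restrict this to the line $\{(g_0,v_0,0)\}\times\mathbb A^1$. Both $\Theta$ and $\tau$ send this line to the point $(g_0,v_0,0)$. Let $E$ be the stalk in question. By (4.2), the constant complex $E$ on $\mathbb A^1$ is isomorphic to $E\otimes\mathrm{AS}(s)$. Since $R\Gamma(\mathbb A^1,\mathrm{AS}(s))=0$, we conclude that $E=0$. ∎

*Proof of Theorem C.* Let $\varpi:Y\to G$ be the projection, and put $i(g)=(g,1,0)$. By Lemma 4.1, the cone $\mathcal C$ of $j_!\mathcal M\to j_*\mathcal M$ is supported on $i(G)$. Hence $\varpi_!\mathcal C=\varpi_*\mathcal C$.

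The action

$$c\cdot(g,v,t)=(g,\lambda(c)v\lambda(c)^{-1},ct)$$

has positive weights on $U\times\mathbb A^1$ and leaves $(g,v^t)$ unchanged. So $j_!\mathcal M$ and $j_*\mathcal M$ are equivariant, and (Q7) gives

$$\varpi_*j_!\mathcal M=i^*j_!\mathcal M=0,\qquad\varpi_!j_*\mathcal M=i^!j_*\mathcal M=0 .$$

It follows that

$$\varpi_*j_*\mathcal M\cong\varpi_*\mathcal C=\varpi_!\mathcal C\cong\varpi_!j_!\mathcal M[1].$$

All these isomorphisms are defined over $\mathbb F_q$.

In the coordinates $(g,v^t,t)$ on $Y^\circ\cong G\times U\times\mathbb G_m$, we have $\mathcal M=\mathcal K\boxtimes\overline{\mathbb Q}_\ell$. Both $R\Gamma(\mathbb G_m)$ and $R\Gamma_c(\mathbb G_m)[1]$ are isomorphic to $\overline{\mathbb Q}_\ell\oplus\overline{\mathbb Q}_\ell(-1)[-1]$. Therefore

$$\mathrm{pr}_*\mathcal K\oplus\mathrm{pr}_*\mathcal K(-1)[-1]\ \cong\ \mathrm{pr}_!\mathcal K\oplus\mathrm{pr}_!\mathcal K(-1)[-1]. \tag{4.3}$$

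The complex $\mathcal K$ is perverse and $\mathrm{pr}$ is affine. By Artin's theorem [BBD, 4.1], $\mathrm{pr}_*\mathcal K$ lies in perverse degrees $\le0$ and $\mathrm{pr}_!\mathcal K$ lies in perverse degrees $\ge0$. So both sides of (4.3) lie in perverse degrees $0$ and $1$. This forces $\mathrm{pr}_*\mathcal K$ and $\mathrm{pr}_!\mathcal K$ to be perverse. Taking ${}^pH^0$ in (4.3) shows that they are isomorphic.

If $A$ is pure of weight $w$, then $\mathcal K$ is pure of weight $w+\dim U$. The functor $\mathrm{pr}_!$ does not increase weights and $\mathrm{pr}_*$ does not decrease them [BBD, 5.1.14]. Purity follows. ∎

## 5. Extending the ground field

Fix $\mathcal L$ with $V_{\mathcal L}\neq0$. Let $A_1,\dots,A_r$ be the $F$-stable members of $\widehat G_{\mathcal L}$, and let $\chi_{i,n}$ be their trace functions on $G_n=G^{F^n}$.

From now on $n\equiv1\pmod N$, where $N$ will be replaced by a multiple finitely many times. For sufficiently divisible $N$ the following hold.

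- The $F^n$-stable nilpotent orbits, and the $F^n$-stable members of $\widehat G_{\mathcal L}$, are exactly the $F$-stable ones.
- The set $\mathcal R$ also represents the $G_n$-orbits in $\mathcal N^{F^n}$, and $A(x)^{F^n}=A(x)^F$. Indeed, the rational orbits in $O_x$ correspond to the $A(x)$-classes in the coset $A(x)F$ of the finite group $A(x)\rtimes\langle F\rangle$. Extending the field corresponds to the $n$-th power map, which is the identity when the order of this group divides $N$.
- The matrix $K(T)$ is the same for $F^n$ as for $F$. This follows from the eigenvalue statement in (Q2).

By Lemma 3.3, the $\chi_{i,n}$ span the same space $V_n$ as a set $\mathcal E_n$ of $r$ irreducible characters of $G_n$. Write

$$\chi_{i,n}=\sum_{\rho\in\mathcal E_n}c_{i\rho}\,\rho .$$

The matrix $c=c(n)$ is unitary.

**Proposition 5.1.** *For suitable $N$ there are bijections $\mathcal E_1\to\mathcal E_n$, $\pi\mapsto\pi_n$, with $\mu_{\pi_n}=\mu_\pi$. Consequently $m_e(\pi_n)=P_{e,\pi}(q^n)$ for all $e\in\mathcal N^F$.*

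*Proof.* Normalize convolution on $G_n$ by the factor $|G_n|^{-1}$, so that $\rho*\rho'=\delta_{\rho\rho'}\,\rho/\rho(1)$. For a linear form $\omega$ on $V_n$ put

$$M(\omega)=\bigl(\omega(\chi_{i,n}*\chi_{j,n})\bigr)_{i,j}=c\cdot\operatorname{diag}\bigl(\omega(\rho)/\rho(1)\bigr)\cdot{}^tc .$$

With indeterminates $z=(z_x)_{x\in\mathcal R}$, consider the three forms

$$m_0(f)=f(1),\qquad\omega_z(f)=\sum_xz_x\,\mu_f(x),\qquad\omega'(f)=\frac1{|G_n|^{2}}\sum_{g,h\in G_n}f(ghg^{-1}h^{-1}).$$

Frobenius's formula gives $\omega'(\rho)=1/\rho(1)$. Hence $M(m_0)$ and $M(\omega')$ are invertible, and

$$M(\omega_z)\,M(m_0)^{-1}M(\omega_z)\,M(\omega')^{-1}=c\cdot\operatorname{diag}\bigl(\omega_z(\rho)^2\bigr)\cdot c^{-1}.$$

The characteristic polynomial of this matrix is

$$\Pi_n(S,z)=\prod_{\rho\in\mathcal E_n}\bigl(S-\omega_z(\rho)^2\bigr).$$

By Proposition 3.4, $\Pi_n$ lies in a finite set $\mathcal Q$ of polynomials that is independent of $n$.

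Call a function of $n$ *exponential* if it is a finite linear combination of functions $\alpha^n$ with $\alpha\in\mathbb C^\times$. By the Grothendieck trace formula, $|G_n|$ is exponential. So are the entries of $|G_n|^3M(\omega)$ for each of our three forms, coefficientwise in $z$. For $\omega_z$ this uses (2.2) and the fact that $K(T)^{-1}$ has polynomial entries. Clearing denominators gives

$$\delta(n)\,\Pi_n(S,z)=\Xi(n;S,z).$$

Here $\delta$ is exponential and never zero on our progression, and $\Xi$ is a polynomial in $S,z$ with exponential coefficients.

Let $\Lambda\subset\mathbb C^\times$ be the group generated by the finitely many $\alpha$ that occur. Enlarge $N$ so that $\Lambda^N=\{\alpha^N:\alpha\in\Lambda\}$ is torsion-free. Write $n=1+Nk$ with $k\geq0$. By Vandermonde's determinant, the functions $k\mapsto\alpha^{Nk}$, $\alpha\in\Lambda$, span a ring isomorphic to the group ring $\mathbb C[\Lambda^N]$. This ring is an integral domain.

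The product $\prod_{\Pi\in\mathcal Q}(\Xi-\delta\Pi)$ vanishes for every $k\ge0$. So one of its factors vanishes for every $k\geq0$. Therefore $\Pi_n=\Pi_1$ for all $n$ in the progression.

Unique factorization now gives bijections with $\mu_{\pi_n}=\pm\mu_\pi$. The sign is $+$, because $P_{0,\pi}$ and $P_{0,\pi_n}$ both have positive leading coefficient by (3.3). ∎

The next lemma turns an asymptotic linear relation between trace functions of pure perverse sheaves into an exact one.

**Lemma 5.2.** *Let $B_1,\dots,B_r$ be perverse sheaves on $G$ over $\mathbb F_q$, pure of weight $\dim G$. Let $H(n)$ be the Gram matrix of their trace functions on $G_n$, for the inner product $|G_n|^{-1}\sum f\bar f'$. Let $N$ be sufficiently divisible. Suppose that at least $r-r_0$ eigenvalues of $H(n)$ tend to $0$ as $n\to\infty$ with $n\equiv1\pmod N$. Then $\operatorname{rank}H(n)\le r_0$ for every $n\equiv1\pmod N$.*

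*Proof.* The simple constituents of the $B_i$ over $\mathbb F_q$ are pure of weight $\dim G$ [BBD, 5.3.1]. A constituent that is not geometrically simple is a direct image from $\mathbb F_{q^m}$ for some $m>1$ [BBD, 5.3.9]. Once $m$ divides $N$, its trace function vanishes for all our $n$.

Choose representatives $S_1,\dots,S_l$ of the geometric isomorphism classes of the remaining constituents. Each of those constituents is a twist of some $S_a$ by a scalar $\alpha$, and $|\alpha|=1$ because the weights agree. Thus

$$t_{B_i,n}=\sum_a b_{ia}(n)\,t_{S_a,n},$$

where each $b_{ia}(n)$ is a fixed finite sum of powers $\alpha^n$ with $|\alpha|=1$.

We have $H(n)=b(n)\,\Omega(n)\,b(n)^*$, where $\Omega(n)$ is the Gram matrix of the $t_{S_a,n}$. Since $|G_n|\sim q^{n\dim G}$, (Q8) shows that $\Omega(n)$ tends to the identity matrix.

Fix $n$. By Dirichlet's approximation theorem there are integers $k_j\to\infty$ such that $\alpha^{Nk_j}\to1$ for all the $\alpha$ that occur. Then

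$$H(n+Nk_j)\longrightarrow b(n)\,b(n)^* .$$

By hypothesis, this limit has rank at most $r_0$. Hence $\operatorname{rank}H(n)\le\operatorname{rank}b(n)\le r_0$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* The finiteness statement and part (b) are contained in Proposition 3.4. Part (a) follows from (3.2), Lemma 3.2 and Proposition 5.1, since by Lemma 3.3 every $\pi$ lies in some $V_{\mathcal L}$.

To prove (c), fix $e$ and keep the notation of §5. For a function $f$ on $G_n$ put

$$(\mathsf W f)(g)=q^{-n\dim U/2}\sum_{u\in U^{F^n}}f(gu)\,\bar\psi\bigl(\mathrm{Tr}\,\eta(u)\bigr).$$

Apply Theorem C to $A_i$ and make a Tate twist by $\frac12\dim U$. We obtain a perverse sheaf $B_i$, pure of weight $\dim G$, whose trace function on $G_n$ is $(-1)^{\dim U}\mathsf W\chi_{i,n}$ for every $n$.

We compute the Gram matrix $H(n)$ of these functions. Realize $\rho\in\mathcal E_n$ as a unitary representation. Let $E_\rho$ be the orthogonal projection onto the subspace where $U^{F^n}$ acts by $\psi\circ\mathrm{Tr}\circ\eta$. Then

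$$(\mathsf W\rho)(g)=q^{n\dim U/2}\operatorname{tr}\bigl(\rho(g)E_\rho\bigr),\qquad\operatorname{rank}E_\rho=q^{n(d(e)-\dim U)}m_e(\rho),$$

where the second equality is (2.2). By Schur orthogonality, the functions $\mathsf W\rho$ are pairwise orthogonal, and

$$\|\mathsf W\rho\|^2=q^{n\dim U}\,\frac{\operatorname{rank}E_\rho}{\rho(1)}=q^{nd(e)}\,\frac{m_e(\rho)}{\rho(1)} .$$

The matrix $c(n)$ is unitary. So by Proposition 5.1 the eigenvalues of $H(n)$ are

$$h_\pi(n)=q^{nd(e)}\,\frac{P_{e,\pi}(q^n)}{P_{0,\pi}(q^n)},\qquad\pi\in\mathcal E_1 .$$

By (3.3), $h_\pi(n)$ tends to $L_e(\pi)/L_0(\pi)$.

Let $r_0$ be the number of $\pi\in\mathcal E_1$ with $L_e(\pi)>0$. Lemma 5.2 gives $\operatorname{rank}H(n)\le r_0$. For large $n$, the $r_0$ eigenvalues with positive limit are nonzero, so all the others are exactly zero. Thus if $L_e(\pi)=0$, then $P_{e,\pi}(q^n)=0$ for infinitely many $n$. Hence $P_{e,\pi}=0$. ∎

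*Proof of Corollary B.* All terms of $L_e(\pi)$ are nonnegative. So $L_e(\pi)>0$ if and only if $e\preceq x$ for some $x\in O_\pi^F$ with $m_x(\pi)\neq0$. The first assertion of (i) is therefore Theorem A(c). For the converse, take $q_0$ larger than every real root of the finitely many nonzero polynomials $P_{e,\pi}$.

For each of these polynomials $P$, the nonzero values of $|P(q)|/q^{\deg P}$ at positive integers $q$ are bounded above and bounded away from zero. Apply this to $P_{e,\pi}$ and $P_{0,\pi}$. When $m_e(\pi)\neq0$, their degrees are $d(\pi)-d(e)$ and $d(\pi)$. This proves (ii). ∎

## 7. Complements

**Full orthogonal groups.** Let $q$ be odd, and let $\pi$ be an irreducible character of $\mathrm O(V)$. By Frobenius reciprocity, $m_e(\pi)$ is the corresponding multiplicity for the restriction of $\pi$ to $\mathrm{SO}(V)$. This restriction is irreducible or a sum of two conjugate characters, whose wave front orbits have the same dimension.

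Define $P_{e,\pi}$ and $L_e(\pi)$ by summing over the constituents. The summands of $L_e(\pi)$ are nonnegative, so they cannot cancel. Hence the finiteness statement, the identity $m_e(\pi)=P_{e,\pi}(q)$, parts (b) and (c) of Theorem A, and Corollary B all hold for $\mathrm O(V)$. Here $O_\pi$ means the union of the wave front orbits of the constituents.

**Comparison with [LW1].** Fix a type and a rational orbit as in [LW1]. For large $q$, their polynomial agrees at $q$ with a member of our finite set. Two distinct polynomials agree at only finitely many points, so the two coincide once $q$ is large enough. In their range, $L_e(\pi)$ is therefore the number given by their combinatorial formula.

**An exceptional example.** By Lemma 3.1, $\beta(e,x)$ is read off from degree zero stalks of intersection complexes. Let $G=G_2$, and let $O$ be the subregular orbit. It has dimension $10$ and component group $S_3$.

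Let $e$ lie in the orbit of dimension $8$. By the tables of Green functions, the degree zero stalks at $e$ for the trivial, reflection and sign local systems on $O$ have dimensions $1,1,0$. Hence $\nu_x^{-1}(e)\cong S_3/S_2$. For the rational orbits $x$ labelled by the identity, a transposition and a $3$-cycle, we get

$$\beta(e,x)=\tfrac12,\quad\tfrac12,\quad0 .$$

So a character with wave front orbit $O$, whose multiplicities on $O^F$ are supported on the third rational orbit, does not occur in $\Gamma_e$. This holds although $e\in\overline O$.

**The converse in Corollary B(i) needs a bound on $q$.** The group $\mathrm U_3(\mathbb F_2)$ has the alternating group $A_4$ as a quotient. Its maximal unipotent subgroup $Q_8$ maps onto the Klein four-group. Let $\pi$ be the inflation of the character of degree $3$ of $A_4$.

The restriction of $\pi$ to $Q_8$ is the sum of the three nontrivial linear characters, so $O_\pi$ is regular. The centre of $Q_8$ acts trivially, so $m_e(\pi)=0$ for $e$ in the minimal orbit. On the other hand $L_e(\pi)=1$, because $\mathcal N$ is normal and centralizers are connected. Here $P_{e,\pi}(T)=T-2$.
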